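\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\bq}{\mathbf Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\cc}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cn}{\mathcal N}
\newcommand{\ct}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\bg}{\bar\gamma}
\newcommand{\la}{\lambda}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
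\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Sharp threshold for the rough stochastic heat equation]
{Stochastic heat equation with rough noise in space:\\ the sharp regularity of the coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear stochastic heat equation on the real line, with a noise that is white in time and fractional in space, of Hurst parameter $H\in(\frac14,\frac12)$. We show that the critical H\"older exponent of the coefficient $\si$ is $\ga_c=\frac1{2H}-\frac14$. If $\si$ has regularity $\ga\ge\ga_c$, then every bounded initial condition gives rise to a unique strong solution, and solutions obey an $L^1$ contraction and a comparison principle. For each $\ga<\ga_c$ we construct a bounded, uniformly positive coefficient of regularity $\ga$ for which pathwise uniqueness fails, uniqueness in law holds, and no strong solution exists. In particular, the Lipschitz condition guarantees strong well-posedness if and only if $H\ge\frac25$.
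\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the It\^o equation
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\si(u)\dot W,\qquad t\ge0,\quad x\in\R .
\end{equation}
Here $\dot W=\partial_t\partial_xW$, and the centered Gaussian field $W$ satisfies
\begin{equation}\label{cov}
\be[W(s,x)W(t,y)]=\tfrac12\,(s\wedge t)\big(|x|^{2H}+|y|^{2H}-|x-y|^{2H}\big),\qquad \tfrac14<H<\tfrac12 .
\end{equation}
We ask how regular $\si$ has to be for \eqref{spde} to have a unique strong solution. Regularity is measured in the H\"older classes $\cc^\ga$ of Section \ref{sec:sol}. They allow linear growth, and $\cc^1$ is the class of Lipschitz functions. We prove that the answer is
\begin{equation}\label{gc}
\ga_c=\frac1{2H}-\frac14 .
\end{equation}
We discuss sufficiency and necessity in turn.

\smallskip\noindent\textbf{(1)}
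For $H<\frac12$ the It\^o isometry involves a fractional Sobolev norm. The map $u\mapsto\si(u)$ is not Lipschitz for this norm unless $\si$ is affine, a case solved by Balan, Jolis and Quer-Sardanyons \cite{BJQ}. Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT} proved existence and uniqueness when $\si$ and $\si'$ are Lipschitz, $\si(0)=0$, and the initial condition is H\"older continuous and suitably integrable. Hu and Wang \cite{HW} removed the condition $\si(0)=0$, assuming for uniqueness that the Lipschitz constant of $\si'$ decays in space. The weakest regularity assumption we know of is due to Gerencs\'er \cite{Ge}, who treats the analogous equation on the torus. He obtains strong well-posedness for $\ga>\frac1{2H}$ and weak existence for $\ga>\frac1{2H}-1$. None of these uniqueness results covers general Lipschitz coefficients, for any $H<\frac12$.

In Theorems \ref{thm:uniq} and \ref{thm:exist} we prove strong existence and pathwise uniqueness for all $\si\in\cc^{\ga_c}$, the endpoint included. The initial condition is any bounded measurable function, and nothing is assumed on the zeros of $\si$. Moreover, two solutions driven by the same noise satisfy
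\[
\be\big[(u(t,x)-v(t,x))^+\big]\le p_t*(u_0-v_0)^+(x),
\]
where $p_t$ is the heat kernel.

The value \eqref{gc} can be guessed as follows. If $|u-v|\approx\ep$, then $\si(u)-\si(v)$ may oscillate by $\ep^\ga$ over distances $\ep^{1/H}$. Multiplied by $\dot W$, this oscillation acts on larger scales like a space-time white noise of intensity $\ep^\theta$, where
\begin{equation}\label{theta}
\theta=\ga+1-\frac1{2H}.
\end{equation}
For white noise the critical exponent is $\frac34$, by the work of Mytnik and Perkins \cite{MP}, of Mueller, Mytnik and Perkins \cite{MMP}, and, at the endpoint, of Li, Xiong and Yang \cite{LXY}. The equation $\theta=\frac34$ gives \eqref{gc}.

Our uniqueness proof follows the short-time linear comparison method invented in \cite{LXY}. One writes $\si(u)-\si(v)=a(u-v)+r$ and compares $u-v$, on short intervals, with the solution of the linear equation with multiplier $a$. For white noise, $a$ is the truncated difference quotient of $\si$. Here we also need a deterministic bound on a fractional derivative of $a$, and at the endpoint no logarithm can be lost. We obtain it by taking difference quotients over intervals whose length is at least a random, spatially regular threshold (Section \ref{sec:lin}).

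\smallskip\noindent\textbf{(2)}
For each $\ga<\ga_c$ we show that pathwise uniqueness fails for a Weierstrass function $\si\in\cc^\ga$ with $1\le\si\le3$, whatever the bounded initial condition (Theorem \ref{thm:nonuniq}). We borrow from \cite{MMP} the idea of injecting positive and negative mass that cancels in the limit, and of showing that the two signs do not annihilate each other. The example of \cite{MMP} is $\si(u)=|u|^\ga$, where $u\equiv0$ is one of the two solutions. In our example $\si$ does not vanish, and the noise acting on the difference of two solutions has to be extracted from their fine oscillations. Annihilation is controlled on a tree of space-time rectangles, by one estimate at each scale.

We also prove that the joint law of $(u,W)$ is unique for bounded, uniformly positive coefficients in a range of exponents reaching below $\ga_c$, when $u_0$ is $H$-H\"older (Theorem \ref{thm:law}). The tool is the generalized coupling of Kulik and Scheutzow \cite{KS}. Han applied it to the heat equation with white noise, where uniqueness in law below $\frac34$ is now known on the torus \cite{Ha1,Ha2}. We have not tried to optimize our range. It suffices to show that our example has \emph{no strong solution}. When $H<\frac25$ this happens for a coefficient with a bounded and H\"older continuous derivative (Corollary \ref{cor:sharp}).

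\smallskip
Section \ref{sec:prelim} fixes the setting. Section \ref{sec:moments} contains the estimates on stochastic convolutions, the regularity of solutions and a compactness lemma. The case $\ga\ge\ga_c$ is treated in Section \ref{sec:wp}, and the case $\ga<\ga_c$ in Section \ref{sec:fail}.

\section{Preliminaries}\label{sec:prelim}

We fix $H\in(\frac14,\frac12)$ and $T>0$, and set $\nu=\frac12-H$. We write $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $\nabla_h\phi(x)=\phi(x+h)-\phi(x)$. Increments and convolutions act on the space variable, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. The positive constants $c,C$ may change at each occurrence.

\subsection{The noise and the stochastic integral}

Let $\cH$ be the homogeneous Sobolev space of order $\nu$ on $\R$, with the norm
\begin{equation}\label{Hnorm}
\|\phi\|_\cH^2=c_{1,H}\int_\R|\hat\phi(\xi)|^2|\xi|^{1-2H}d\xi
=c_{2,H}\int_{\R^2}|\nabla_h\phi(x)|^2|h|^{2H-2}\,dx\,dh .
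\end{equation}
For suitable constants $c_{1,H},c_{2,H}$, the field \eqref{cov} is a cylindrical Wiener process on $\cH$; see \cite[Section 2]{HHLNT}. We identify it with the independent Brownian motions $W^j_t=W(\1_{[0,t]}e_j)$, where $(e_j)$ is an orthonormal basis of $\cH$. Filtrations $(\cf_t)$ satisfy the usual conditions. We call $W$ a \emph{noise} for $(\cf_t)$ if it is adapted and its increments after time $t$ are independent of $\cf_t$. For predictable $\phi$ with paths in $L^2(0,T;\cH)$, the integral $\int_0^t\int_\R\phi\,dW$ is a continuous local martingale with bracket $\int_0^t\|\phi(s)\|^2_\cH ds$. We use the Burkholder, stochastic Fubini and Girsanov theorems for this integral \cite{DPZ}.

Plancherel's identity and the Sobolev inequality give
\begin{equation}\label{sob}
\|\nabla_h\phi\|_{L^2}\le C|h|^\nu\|\phi\|_\cH,\qquad \|\phi\|_{L^{1/H}}\le C\|\phi\|_\cH .
\end{equation}
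If the supports of $\phi$ and $\psi$ are at distance at least $d$, polarization of \eqref{Hnorm} gives
\begin{equation}\label{far}
|\langle\phi,\psi\rangle_\cH|\le Cd^{2H-2}\|\phi\|_{L^1}\|\psi\|_{L^1}.
\end{equation}
For $\eta>0$ the regularized noise is defined by $\int\phi\,dW^\eta=\int(p_\eta*\phi)\,dW$, and $W^0=W$. Convolution with $p_\eta$ is a contraction of $\cH$ which tends strongly to the identity as $\eta\to0$. Also $\|p_\eta*\phi\|_\cH\le C_\eta\|\phi\|_{L^1}$. We set
\[
\Phi^\eta_{t_0}[g](t,x)=\int_{t_0}^t\int_\R p_{t-s}(x-y)g(s,y)\,W^\eta(ds,dy),
\]
and omit $\eta$ or $t_0$ when it is zero.

\subsection{Coefficients and solutions}\label{sec:sol}

For $0<\ga\le1$ we say that $\si\in\cc^\ga$ if, for some constant $C$,
\[
|\si(0)|\le C,\qquad |\si(y)-\si(y')|\le C\big(|y-y'|^\ga+|y-y'|\big).
\]
For $1<\ga<2$ we require instead
\[
|\si(0)|+|\si'(y)|\le C,\qquad|\si'(y)-\si'(y')|\le C|y-y'|^{\ga-1}.
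\]
The best constant is the norm of $\si$. These classes decrease as $\ga$ increases. We put $\bg=\ga\wedge1$ and always assume that $\frac1{2H}-1<\ga<2$, so that $H\bg>\nu$. An exponent $\beta$ is \emph{admissible} if $\beta<H$ and $\beta\bg>\nu$.

We need to add a source term to \eqref{spde}. A \emph{forcing} is a predictable field $f$ with $\sup_{t,x}\|f(t,x)\|_p<\infty$ for all $p$. Initial conditions are deterministic, bounded and measurable.

\begin{definition}\label{def:sol}
A solution with data $(\si,u_0,f)$, driven by $W^\eta$, is an adapted field $u$, continuous on $(0,T]\times\R$, with the following two properties. For some admissible $\beta$, the process
\begin{equation}\label{path}
\Lambda_t=\sup_{0<s\le t,\ x\in\R,\ 0<|h|\le1}s^{1/4}e^{-|x|/2}\Big(|u(s,x)|+\frac{|\nabla_hu(s,x)|}{|h|^\beta}\Big)
\end{equation}
satisfies $\Lambda_T<\infty$ a.s. For each $(t,x)$, almost surely,
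\begin{equation}\label{mild}
u(t,x)=p_t*u_0(x)+\int_0^tp_{t-s}*f(s)(x)\,ds+\Phi^\eta[\si(u)](t,x).
\end{equation}
The solution is \emph{strong} if it is adapted to the augmented filtration of $W$.
\end{definition}

Unless stated otherwise $\eta=0$, and solutions of \eqref{spde} are those with $f=0$. Condition \eqref{path} makes the stochastic integral well defined, by Lemma \ref{lem:kernel} below. No moments are assumed. \emph{Pathwise uniqueness} means that two solutions on the same filtered space, with the same data and noise, coincide. If $\eta>0$ and $\si$ is Lipschitz, the usual Picard iteration gives a strong solution.

\section{Moment estimates and regularity of solutions}\label{sec:moments}

\subsection{Bounds on stochastic convolutions}

The estimates below are weighted variants of those in \cite[Section 3]{HHLNT}. For $\ell>0$ put
\[
\cn^{(\ell)}g(y)=\Big(\int_{|h|\le\ell}|\nabla_hg(y)|^2|h|^{2H-2}dh\Big)^{1/2},\qquad
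\phi^\sharp=(\cn^{(\ell)}\phi)^2+\ell^{2H-1}\phi^2 .
\]
For random $g$, we define $\cn^{(\ell)}_pg$ in the same way with $\|\nabla_hg(y)\|_p$ in place of $|\nabla_hg(y)|$. We omit $\ell$ when $\ell=1$.

\begin{lemma}\label{lem:kernel}
For all $\ell>0$,
\begin{equation}\label{prod}
\|\phi g\|_\cH^2\le C\int_\R\big[\phi^2(\cn^{(\ell)}g)^2+\phi^\sharp g^2\big]dy .
\end{equation}
Let $0<t\le(T+1)\ell^2$ and $|k|\le\ell$. If $(\phi,\omega)=(p_t,1)$ or $(\phi,\omega)=(\nabla_kp_t,1\wedge\frac{k^2}t)$, then
\begin{equation}\label{kernel}
\int_\R e^{|y|/\ell}\phi^2\,dy\le C\omega\,t^{-1/2},\qquad \int_\R e^{|y|/\ell}\phi^\sharp\,dy\le C\omega\,t^{H-1}.
\end{equation}
\end{lemma}

\begin{proof}
The part $|h|>\ell$ of \eqref{Hnorm} is at most $C\ell^{2H-1}\|\phi g\|_{L^2}^2$. For $|h|\le\ell$, write $\nabla_h(\phi g)=\phi\nabla_hg+g(\cdot+h)\nabla_h\phi$ and translate the second term. This proves \eqref{prod}.

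For \eqref{kernel} we may take $\ell=1$, by scaling. We have $\int e^{|y|}|\partial_y^jp_t|^2dy\le Ct^{-1/2-j}$ for $j\le2$, and a translation by at most $2$ changes these integrals by a bounded factor. Bound each increment either by the function or by its derivative. This gives the first estimate, and also $\int e^{|y|}|\nabla_h\phi|^2dy\le C\omega t^{-1/2}(1\wedge h^2/t)$ for $|h|\le1$. The second estimate now follows from
\begin{equation}\label{hint}
\int_\R(1\wedge h^2/t)|h|^{2H-2}dh=Ct^{H-1/2}.\qedhere
\end{equation}
\end{proof}

For deterministic $\phi_s$, predictable $g$, $p\ge2$ and $\eta\ge0$, the inequalities of Burkholder and Minkowski and \eqref{prod} yield
\begin{equation}\label{bdg}
\Big\|\int\!\!\int_\R\phi_s(y)g(s,y)W^\eta(ds,dy)\Big\|_p^2\le C_p\int\!\!\int_\R\big[\phi_s^2(\cn_p^{(\ell)}g)^2+\phi_s^\sharp\|g\|_p^2\big]dy\,ds .
\end{equation}
Inserting \eqref{kernel}, we get the following statement.

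\begin{proposition}\label{prop:point}
Let $t-t_0\le(T+1)\ell^2$, $|k|\le\ell$ and $x\in\R$. Suppose that, for all $y$,
\[
\|g(s,y)\|_p\le G_0(s)e^{|y-x|/2\ell},\qquad \cn_p^{(\ell)}g(s,y)\le G_1(s)e^{|y-x|/2\ell}.
\]
Then
\[
\|\Phi^\eta_{t_0}[g](t,x)\|_p^2\le C_p\int_{t_0}^t\big[(t-s)^{H-1}G_0(s)^2+(t-s)^{-1/2}G_1(s)^2\big]ds .
\]
The same bound holds for $\|\nabla_k\Phi^\eta_{t_0}[g](t,x)\|_p^2$, with the additional factor $1\wedge\frac{k^2}{t-s}$ in the integral.
\end{proposition}

We also need an integrated version. Set
\[
[g]_0^2=\int_\R e^{-|x|}\,\be[g(x)^2]\,dx,\qquad [g]_1^2=\int_\R e^{-|x|}\,\be[(\cn g(x))^2]\,dx .
\]
Fix $m>\frac4{4H-1}$. For an interval $I=[t_0,t_0+\tau]\subset[0,T]$ let
\[
\tn g=[g]_0+\tau^{1/4-H/2}[g]_1,\qquad \tn g_I=\Big(\frac1\tau\int_I\tn{g(s)}^mds\Big)^{1/m}.
\]

\begin{proposition}\label{prop:int}
We have $\sup_{t\in I}\tn{\Phi^\eta_{t_0}[g](t)}\le C\tau^{H/2}\tn g_I$, with $C$ independent of $\eta$ and $I$.
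\end{proposition}

\begin{proof}
Write $\Phi=\Phi^\eta_{t_0}[g](t)$. Integrate \eqref{bdg}, with $p=2$, against $e^{-|x|}\le e^{-|y|}e^{|x-y|}$. By \eqref{kernel} and \eqref{hint},
\begin{align*}
[\Phi]_0^2&\le C\int_{t_0}^t\big((t-s)^{H-1}[g(s)]_0^2+(t-s)^{-1/2}[g(s)]_1^2\big)ds,\\
[\Phi]_1^2&\le C\int_{t_0}^t\big((t-s)^{2H-3/2}[g(s)]_0^2+(t-s)^{H-1}[g(s)]_1^2\big)ds .
\end{align*}
All four exponents exceed $-1+\frac2m$, so H\"older's inequality concludes the proof.
\end{proof}

\subsection{H\"older continuity and compactness}

\begin{proposition}\label{prop:reg}
Every solution satisfies, for $p\ge2$, $0<t\le t'\le T$ and $x,x'\in\R$,
\begin{equation}\label{reg}
\|u(t,x)\|_p\le C,\qquad\|u(t',x')-u(t,x)\|_p\le Ct^{-H/2}\big(|t'-t|^{1/2}+|x'-x|\big)^H .
\end{equation}
The constant does not depend on $\eta$. It depends on the data only through bounds on the $\cc^\ga$ norm of $\si$, on $\sup|u_0|$ and on $\sup\|f\|_p$. If $u_0$ is $H$-H\"older, the factor $t^{-H/2}$ may be replaced by a constant. Conversely, a continuous field which satisfies \eqref{reg} for all $p$ has $\Lambda_T<\infty$ a.s. for every $\beta<H$.
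\end{proposition}

\begin{proof}
Let $T_n=\inf\{t:\Lambda_t>n\}$. Let $u^n$ be the right-hand side of \eqref{mild} with $\si(u)$ replaced by $g=\1_{\{s<T_n\}}\si(u)$. Then $u^n(t)=u(t)$ on $\{t<T_n\}$. Fix $x_0$ and put
\[
Y(t)=1+\sup_{x,\ 0<|h|\le1}e^{-|x-x_0|}\big(\|u^n(t,x)\|_p^2+|h|^{-2\beta}\|\nabla_hu^n(t,x)\|_p^2\big).
\]
Since $\beta\bg>\nu$, we have $\|g(s,y)\|_p^2+(\cn_pg(s,y))^2\le CY(s)e^{|y-x_0|}$. By the definition of $T_n$, the same holds with $C_{n,x_0}s^{-1/2}$ in place of $Y(s)$. Apply Proposition \ref{prop:point} with $1\wedge(h^2/r)\le|h|^{2\beta}r^{-\beta}$. The second bound shows that $Y$ is integrable, and the first gives
\[
Y(t)\le Ct^{-\beta}+C\int_0^t(t-s)^{H-\beta-1}Y(s)\,ds .
\]
Iterating this inequality yields $Y(t)\le Ct^{-\beta}$, uniformly in $n$ and $x_0$. Take $x=x_0$ and let $n\to\infty$. By Fatou's lemma, $\si(u)$ satisfies the hypotheses of Proposition \ref{prop:point} with $G_0^2=G_1^2=Cs^{-\beta}$. Hence $\|u(t,x)\|_p\le C$, because $\beta<H$. We may therefore take $G_0=C$, and for $|h|\le1$,
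\[
\|\nabla_h\Phi^\eta[\si(u)](t,x)\|_p^2\le C\int_0^t\Big(1\wedge\frac{h^2}{t-s}\Big)\big[(t-s)^{H-1}+(t-s)^{-1/2}s^{-\beta}\big]ds\le Ct^{-H}|h|^{2H}.
\]
The other two terms of \eqref{mild} obey the same bound. This proves \eqref{reg} for $t'=t$. For time increments, restart \eqref{mild} at time $t$. The spatial bound controls $p_{t'-t}*u(t)-u(t)$, and Proposition \ref{prop:point} controls $\Phi_t^\eta[\si(u)](t')$. If $u_0$ is $H$-H\"older, the term $t^{-\beta}$ is absent throughout.

For the converse, Kolmogorov's criterion shows that the parabolic $\beta$-H\"older norm of $u$ on $[2^{-n-1}T,2^{-n}T]\times[j-1,j+2]$ has expectation at most $C2^{nH/2}$. This is summable against $2^{-n/4}e^{-|j|/2}$. In particular, the same $\beta$ can be used for all solutions.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u_n$ be solutions with data $(\si_n,u_0,f_n)$, driven by $W^{\eta_n}$, where $0\le\eta_n\to0$. Assume that $(\si_n)$ is bounded in $\cc^\ga$ and tends to $\si$ locally uniformly, and that $\sup_{n,t,x}\|f_n(t,x)\|_p<\infty$ for all $p$. Then $(u_n)$ is tight in $C((0,T]\times\R)$. If $(u_n,W)$ converges in law to $(u,W)$, then $u$ satisfies \eqref{reg}, $W$ is a noise for the filtration generated by $(u,W)$, and for each $(t,x)$,
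\[
\big(u_n,W,\Phi^{\eta_n}[\si_n(u_n)](t,x)\big)\longrightarrow\big(u,W,\Phi[\si(u)](t,x)\big)\quad\text{in law}.
\]
The same holds jointly for finitely many such sequences with a common $W$.
\end{lemma}

\begin{proof}
Tightness follows from \eqref{reg}. Both \eqref{reg} and the independence of increments pass to the limit. By Skorokhod's theorem we may assume that copies $(u_n,W_n)$ converge a.s. to $(u,W)$. Put
\[
\phi_n(s)=p_{\eta_n}*[p_{t-s}(x-\cdot)\si_n(u_n(s))],\qquad\phi(s)=p_{t-s}(x-\cdot)\si(u(s)).
\]
By \eqref{prod}, \eqref{reg} and dominated convergence, $\phi_n\to\phi$ in $L^2(\Omega\times[0,t];\cH)$.

Divide $[0,t]$ into $N$ equal intervals. Let $\Pi_N$ project onto $e_1,\dots,e_N$ and replace a function, on each interval, by its mean over the previous one (by $0$ on the first). These contractions tend strongly to the identity, so $\Pi_N\phi_n-\phi_n\to0$ in $L^2$, uniformly in $n$. For fixed $N$, the integral $\int\Pi_N\phi_n\,dW_n$ is a finite sum, and it converges in probability to $\int\Pi_N\phi\,dW$. The It\^o isometry completes the proof. The argument is identical for several sequences.
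\end{proof}

\section{Existence and uniqueness at the critical exponent}\label{sec:wp}

In this section $\ga=\ga_c\in(\frac34,\frac74)$ and $\si\in\cc^\ga$. We shall use that
\begin{equation}\label{gap}
\ga_c-\Big(1-\frac H2\Big)=\frac{(1-2H)(2-H)}{4H}>0 .
\end{equation}

\subsection{Linearization of the coefficient}\label{sec:lin}

Let $A(y,l)=[\si(y+l/2)-\si(y-l/2)]/l$. Fix $\ep\in(0,1]$. For $u,v\in\R$ and $\rho\ge\ep$ define
\begin{equation}\label{ar}
\begin{gathered}
a=A\Big(\frac{u+v}2,\,|u-v|\vee\rho\Big),\qquad r=\si(u)-\si(v)-a(u-v),\\
\zeta=(\rho/\ep)^2\,\1_{\{0<|u-v|<\rho\}}.
\end{gathered}
\end{equation}
Note that $r=0$ whenever $\zeta=0$. Put $\ga_+=(\ga-1)^+$.

\begin{lemma}\label{lem:ar}
Let $a',r',\zeta'$ correspond to a second triple $(u',v',\rho')$, and let $\Delta=|u-u'|+|v-v'|+|\rho-\rho'|$. For every $\alpha\in[\ga_+,\bg]$,
\begin{align}
|a|&\le C\ep^{\bg-1},& |a-a'|&\le C\ep^{\ga-1}(\Delta/\ep)^\alpha(\rho/\ep)^{\ga_+-\alpha},\label{abound}\\
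|r|&\le C\ep^\ga\zeta,& |r-r'|&\le C\ep^\ga(\zeta+\zeta')(1\wedge\Delta/\ep)^{\bg}.\label{rbound}
\end{align}
\end{lemma}

\begin{proof}
Let $(y,l)$ and $(y',l')$ be the two arguments of $A$. Then $|y-y'|\le\Delta/2$ and $|l-l'|\le\Delta$. The last inequality follows from the bound on $|r|$ when $\Delta>\ep$. By symmetry, it remains to prove it when $\Delta\le\ep$ and $\zeta\ne0$.

\emph{Case $\ga\le1$.} We have $|a|\le C(l^{\ga-1}+1)\le C\ep^{\ga-1}$. Since $l(a-a')=(la-l'a')+a'(l'-l)$,
\[
|a-a'|\le C\rho^{-1}(\Delta^\ga+\ep^{\ga-1}\Delta).
\]
Combining the two bounds gives $|a-a'|\le C\ep^{\ga-1}(1\wedge\Delta/\rho)^\ga$, which implies \eqref{abound}. If $\zeta\neq0$, then $|r|\le C(\rho^\ga+\rho)\le C\ep^\ga\zeta$. If also $\Delta\le\ep$, then
\[
|r-r'|\le C\Delta^\ga+|a'|\Delta+\rho|a-a'|\le C\ep^\ga\zeta\,(\Delta/\ep)^\ga .
\]

\emph{Case $\ga>1$.} The formula $A(y,l)=\int_{-1/2}^{1/2}\si'(y+sl)ds$ gives $|a|\le C$ and $|a-a'|\le C\Delta^{\ga-1}$. Differentiating the definition of $A$ gives $|\partial_yA|+|\partial_lA|\le Cl^{\ga-2}$. Hence $|a-a'|\le C\Delta\rho^{\ga-2}$ if $\Delta\le\rho/2$, and the previous bound extends this to all $\Delta$. Interpolation yields \eqref{abound}.

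Subtracting a linear function from $\si$ changes neither $r$, $r'$ nor $a-a'$, so we may assume $\si'(y)=0$. If $\zeta\ne0$ and $\Delta\le\ep$, all the points involved lie within $3\rho$ of $y$, where $|\si'|\le C\rho^{\ga-1}$. Thus $|r|\le C\rho^\ga$ and $|r-r'|\le C\rho^{\ga-1}\Delta+\rho|a-a'|\le C\rho^{\ga-1}\Delta$. This proves \eqref{rbound}.
\end{proof}

We now raise the threshold $\rho$ at the places where two given solutions are unusually rough.

\begin{proposition}\label{prop:lin}
Let $u,v$ be solutions and $t_0>0$. For each $\ep\in(0,1]$ there are predictable fields $a,r$ on $[t_0,T]\times\R$ such that $\si(u)-\si(v)=a(u-v)+r$ and
\[
|a|\le C\ep^{\bg-1},\qquad\cn a\le C\ep^{-1/4},\qquad[r(t)]_0\le\ep^\ga Z_\ep(t),\qquad[r(t)]_1\le\ep^{3/4}Z_\ep(t).
\]
Here $C$ is deterministic and independent of $\ep$. The deterministic functions $Z_\ep$ are uniformly bounded and tend to $0$ pointwise as $\ep\to0$.
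\end{proposition}

\begin{proof}
We have $\ga_+<\nu/H<\bg$. Choose $\alpha\in(\ga_+,\nu/H)$ and put $q=\alpha/(\alpha-\ga_+)$. Then choose $\delta>0$ such that
\begin{equation}\label{delta}
(H-\delta)\bg>\nu,\qquad(H+\delta)\alpha<\nu,\qquad2\delta q<H .
\end{equation}
Let $\ell=\ep^{1/H}$. We suppress the time variable.

\emph{Step 1: The threshold.} Define
\begin{gather*}
\xi(x)=1+\sup_{y\ne y'}\frac{|u(y)-u(y')|+|v(y)-v(y')|}{\ep\,(|y-y'|/\ell)^{H-\delta}\,(1+|y-x|/\ell+|y'-x|/\ell)^{2\delta}},\\
\rho(x)=\sup_y\big(\ep\,\xi(y)^q-|x-y|^H\big).
\end{gather*}
By \eqref{reg}, the process $z\mapsto u(x+\ell z)/\ep$ is $H$-H\"older in every $L^p(\Omega)$, uniformly in $\ep$, $x$ and $t\ge t_0$. By Kolmogorov's criterion and scaling, its $(H-\delta)$-H\"older seminorm on $[-2^n,2^n]$ is at most $C_p2^{n\delta}$ in $L^p(\Omega)$. The same holds for $v$. Summing against $2^{-2n\delta}$ gives $\|\xi(x)\|_p\le C_p$.

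Next, $\xi(y)\le\xi(x)(1+2|x-y|/\ell)^{2\delta}$. Therefore
\[
\rho(x)/\ep\le\sup_{z\ge0}\big(\xi(x)^q(1+2z)^{2\delta q}-z^H\big)\le C\xi(x)^{qH/(H-2\delta q)} .
\]
We conclude that
\begin{equation}\label{rho}
\rho\ge\ep\xi^q\ge\ep,\qquad|\nabla_h\rho|\le|h|^H,\qquad\|\rho(x)\|_p\le C_p\,\ep .
\end{equation}
The suprema can be taken over rationals, so $\rho$ is predictable. Define $a,r,\zeta$ by \eqref{ar}. On the $dt\otimes d\bp$-null set where $\xi=\infty$, put $a=0$ instead.

\emph{Step 2: The multiplier.} By the definition of $\xi$ and \eqref{rho},
\[
\Delta:=|\nabla_hu|+|\nabla_hv|+|\nabla_h\rho|\le\ep\,\xi\,(|h|/\ell)^{H-\delta}(1+|h|/\ell)^{2\delta}.
\]
Use \eqref{abound} with the exponent $\bg$ for $|h|\le\ell$, and with the exponent $\alpha$ for $|h|>\ell$. In both cases the power of $\rho/\ep\ge\xi^q$ absorbs that of $\xi$. By \eqref{delta},
\begin{align*}
(\cn a)^2&\le C\ep^{2\ga-2}\Big(\int_0^\ell(h/\ell)^{2(H-\delta)\bg}h^{2H-2}dh+\int_\ell^\infty(h/\ell)^{2(H+\delta)\alpha}h^{2H-2}dh\Big)\\
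&\le C\ep^{2\ga-2}\ell^{2H-1}=C\ep^{-1/2}.
\end{align*}

\emph{Step 3: The remainder.} Since $\|\Delta\|_4\le C|h|^H$, inequality \eqref{rbound} gives
\[
\|\nabla_hr(x)\|_2\le C\ep^\ga\big(\|\zeta(x)\|_4+\|\zeta(x+h)\|_4\big)(1\wedge|h|/\ell)^{H\bg}.
\]
Moreover $\ep^{2\ga}\int_\R(1\wedge|h|/\ell)^{2H\bg}|h|^{2H-2}dh=C\ep^{3/2}$. So both bounds on $r$ hold with $Z_\ep^2=C\int e^{-|x|}\|\zeta(x)\|_4^2\,dx$. Finally,
\[
\|\zeta(x)\|_4\le\|\rho(x)/\ep\|_{16}^2\;\bp\big(0<|u(x)-v(x)|<\rho(x)\big)^{1/8}.
\]
This is bounded, and it tends to zero because $\rho(x)\to0$ in probability.
\end{proof}

\subsection{Uniqueness and comparison}

The point of the next lemma is that its bound does not involve $a$.

\begin{lemma}\label{lem:pos}
Let $\eta>0$, let $a$ be a bounded predictable field and $f$ a forcing, and let $z_0$ be an $\cf_{t_0}$-measurable field with bounded second moments. The equation
\[
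z(t)=p_{t-t_0}*z_0+\int_{t_0}^tp_{t-s}*f(s)\,ds+\Phi^\eta_{t_0}[az](t)
\]
has a solution with bounded second moments, and
\[
\be[z(t)^+]\le p_{t-t_0}*\be[z_0^+]+\int_{t_0}^tp_{t-s}*\be[f(s)^+]\,ds .
\]
If $z_0$ is $H$-H\"older in $L^2(\Omega)$, then so is $z(t)$, uniformly in $t$.
\end{lemma}

\begin{proof}
The bound $\|p_\eta*\phi\|_\cH\le C_\eta\|\phi\|_{L^1}$ shows that the Picard series converges in $L^2(\Omega)$, uniformly. Together with $\|\nabla_hp_s\|_{L^1}^2\le C(1\wedge h^2/s)$, it also gives the last assertion.

Let $B$ be an independent Brownian motion and $Y_s=x+B_{t-s}$. For a fixed path of $B$, let $\ce_s>0$ be the stochastic exponential over $[s,t]$ of the martingale $\int\!\int a(s',Y_{s'})p_\eta(Y_{s'}-y)W(ds',dy)$. Its bracket is bounded. We have the Feynman--Kac formula
\[
z(t,x)=\be_B\Big[z_0(Y_{t_0})\ce_{t_0}+\int_{t_0}^tf(s,Y_s)\ce_s\,ds\Big].
\]
Indeed, expanding $\ce_s$ into iterated integrals and using the Markov property of $B$ reproduces the Picard series term by term. Now take positive parts and use $\be[\ce_s\,|\,\cf_s]=1$.
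\end{proof}

\begin{theorem}\label{thm:uniq}
Let $\si\in\cc^{\ga_c}$. Let $u$ and $v$ be solutions driven by the same noise, with data $(\si,u_0,f)$ and $(\si,v_0,g)$. Then for all $t\in(0,T]$ and $x\in\R$,
\begin{equation}\label{contr}
\be\big[(u-v)^+(t,x)\big]\le p_t*(u_0-v_0)^+(x)+\int_0^tp_{t-s}*\be\big[(f-g)^+(s)\big](x)\,ds .
\end{equation}
In particular, pathwise uniqueness holds, and $u\le v$ whenever $u_0\le v_0$ and $f\le g$.
\end{theorem}

\begin{proof}
Put $w=u-v$ and fix $0<t_0<t$. Let $\tau=(t-t_0)/N$, $t_j=t_0+j\tau$ and $I_j=[t_j,t_{j+1}]$. Apply Proposition \ref{prop:lin} with $\ep=K\tau$, where $K\ge1$ will be fixed below and $N$ is large.

\emph{Step 1: One interval.} On $I_j$, let $z$ be given by Lemma \ref{lem:pos} with initial value $w(t_j)$ and forcing $f-g$. The difference $e=w-z$ has $\tn e_{I_j}<\infty$ and satisfies
\[
e=\Phi^\eta_{t_j}[ae]+\Phi_{t_j}[r]+\Theta^\eta,\qquad\Theta^\eta=\Phi_{t_j}[aw]-\Phi_{t_j}^\eta[aw].
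\]
By the It\^o isometry and dominated convergence, $\tn{\Theta^\eta(s)}\to0$ boundedly as $\eta\to0$. Choose $\eta$ such that $\tn{\Theta^\eta}_{I_j}+\tn{\Theta^\eta(t_{j+1})}\le\tau^2$.

Since $\cn(ae)\le\sup|a|\,\cn e+|e|\,\cn a$, we have
\[
\tau^{H/2}\tn{ae}\le C\big(\tau^{H/2}\ep^{\bg-1}+\tau^{1/4}\ep^{-1/4}\big)\tn e\le C\big(\tau^{H/2+\bg-1}+K^{-1/4}\big)\tn e .
\]
By \eqref{gap}, the power of $\tau$ on the right is positive, and also $\tau^{H/2}\tn{r(s)}\le2\ep Z_\ep(s)$. Fix $K$ large. For all large $N$, Proposition \ref{prop:int} then gives
\[
\tn{e(s)}\le\tfrac12\tn e_{I_j}+C\ep\Big(\frac1\tau\int_{I_j}Z_\ep^m\Big)^{1/m}+\tn{\Theta^\eta(s)},\qquad s\in I_j .
\]
Take the $L^m$ mean in $s$ to bound $\tn e_{I_j}$, and then take $s=t_{j+1}$. We obtain
\begin{equation}\label{onestep}
[e(t_{j+1})]_0\le C\tau\Big(\frac1\tau\int_{I_j}Z_\ep^m\Big)^{1/m}+C\tau^2 .
\end{equation}

\emph{Step 2: Summation.} Let $b_j=\be|e(t_{j+1})|$. By Lemma \ref{lem:pos},
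\[
\be[w(t_{j+1})^+]\le p_\tau*\be[w(t_j)^+]+\int_{I_j}p_{t_{j+1}-s}*\be[(f-g)^+(s)]\,ds+b_j .
\]
Iterating, we find
\begin{equation}\label{iter}
\be[w(t)^+]\le p_{t-t_0}*\be[w(t_0)^+]+\int_{t_0}^tp_{t-s}*\be[(f-g)^+(s)]\,ds+\sum_{j<N}p_{t-t_{j+1}}*b_j .
\end{equation}
The heat semigroup is bounded on $L^1(e^{-|x|}dx)$ up to time $T$. By \eqref{onestep} and H\"older's inequality, the norm of the last sum in this space is at most $C\|Z_\ep\|_{L^m(t_0,t)}+C\tau$. This tends to $0$ as $N\to\infty$. So \eqref{iter} holds without the sum for almost every $x$, and then for every $x$ by continuity.

Finally, $\be[w(t_0)^+]\le p_{t_0}*(u_0-v_0)^++o(1)$ uniformly as $t_0\to0$, by \eqref{mild}, \eqref{reg} and Proposition \ref{prop:point}. This proves \eqref{contr}.
\end{proof}

\subsection{Existence of the solution}

As in \cite{HHLNT}, we use the lemma of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}. It states that random elements of a Polish space converge in probability if every pair of subsequences has a further subsequence converging jointly in law to a measure carried by the diagonal.

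\begin{theorem}\label{thm:exist}
Let $\si\in\cc^{\ga_c}$, and let $u_0$ and $f$ be deterministic, bounded and measurable. Then there is a strong solution with data $(\si,u_0,f)$. It is pathwise unique and satisfies \eqref{reg}.
\end{theorem}

\begin{proof}
Let $u_n$ be the strong solution with the Lipschitz coefficient $p_{1/n}*\si$, driven by $W^{1/n}$. By Lemma \ref{lem:comp}, any pair of subsequences has a further subsequence that converges in law, jointly with $W$, to two solutions with data $(\si,u_0,f)$ and a common noise. They coincide by Theorem \ref{thm:uniq}. Hence $u_n$ converges in probability in $C((0,T]\times\R)$. The limit is adapted to $W$, and it is a solution by Lemma \ref{lem:comp}.
\end{proof}

\section{The equation below the critical exponent}\label{sec:fail}

Since the classes $\cc^\ga$ are nested, it is enough to consider exponents close to $\ga_c$. Let
\[
\ga_*=\frac1{2H}-\frac2{7+2H}=\ga_c-\frac{1-2H}{4(7+2H)},
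\]
and fix $\ga\in(\ga_*,\ga_c)$ with $\ga\ne1$. By \eqref{theta} and \eqref{gap},
\begin{equation}\label{range}
\frac12<\frac{5+2H}{7+2H}<\theta<\frac34,\qquad\bg>1-\frac H2>\frac34,\qquad\ga<\frac74 .
\end{equation}
We write $O(d^\infty)$ for a quantity bounded by $C_Nd^N$ for every $N$.

\subsection{The coefficient}

Let $b=2^{16}$ and
\begin{equation}\label{weier}
\si_J(y)=2+\sum_{j=1}^Jb^{-j\ga}\cos(b^jy),\qquad1\le J\le\infty .
\end{equation}
These functions take values in $[1,3]$. They are bounded in $\cc^\ga$ uniformly in $J$, as one sees by splitting the series of $\si_J$ or $\si_J'$ at $b^{-j}\approx|y-y'|$. For $J<\infty$ they belong to $\cc^{\ga_c}$.

\begin{lemma}\label{lem:osc}
Let $1\le j\le J$, $\ep=b^{-j}$, $z\in[\ep/2b,2\ep]$ and $g(y)=\si_J(y+z)-\si_J(y)$. For all $y_0,g_0\in\R$, the set of $y\in[y_0,y_0+2\pi\ep]$ with $|g(y)-g_0|\ge\ep^\ga/8b$ has measure at least $2\pi\ep/3$.
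\end{lemma}

\begin{proof}
Consider $g(y+\pi\ep)-g(y)$. The terms of index $i>j$ vanish, because $b$ is even. The terms with $i<j$ contribute at most $\pi\ep z\sum_{i<j}b^{i(2-\ga)}\le\frac\pi{15}z\ep^{\ga-1}$. The term $i=j$ equals
\[
4\ep^\ga\sin\frac z{2\ep}\,\sin\frac{y+z/2}\ep .
\]
The last sine is at least $\frac12$ in absolute value on two thirds of $[y_0,y_0+\pi\ep]$. For such $y$,
\[
|g(y+\pi\ep)-g(y)|\ge\Big(\sin1-\frac\pi{15}\Big)z\ep^{\ga-1}\ge\frac{\ep^\ga}{4b},
\]
so that $y$ or $y+\pi\ep$ belongs to the set in question.
\end{proof}

\subsection{Differences of ordered solutions}

Fix $u_0$. Choose $\delta>0$ such that $1/\delta$ is an integer and
\begin{equation}\label{delta2}
5\delta\le3-4\theta,\qquad2+\delta<1/H .
\end{equation}
For an integer $k\ge2$ put
\[
d=2^{-k/\delta},\qquad\tau=d^{2+\delta},\qquad\mu=\tau d,\qquad\kappa=k^{-2}.
\]
The \emph{rectangles of generation $k$} are the half-open cells of the grid $\tau\mathbb Z\times d\mathbb Z$. Each has area $\mu$ and is the union of $2^{1+3/\delta}$ rectangles of generation $k+1$, its \emph{children}. We only use rectangles contained in $[T/2,T]\times[0,1]$. The \emph{core} $Q^\circ$ of $Q=[t_0,t_2)\times I$ is obtained by removing a strip of relative width $\kappa$ along each of the four sides. Thus $Q^\circ=[t_0+\kappa\tau,t_1)\times I^\circ$, where $t_1=t_2-\kappa\tau$.

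\begin{definition}
A \emph{cluster} attached to $Q$ is a difference $X=u^+-u^-$, where $u^\pm$ are the strong solutions with data $(\si_J,u_0,f^\pm)$. Here $J<\infty$ satisfies $b^{-J}\le d^{2+2\delta}$, and $f^\pm$ are deterministic functions with $|f^\pm|\le1$ and $0\le f^+-f^-\le2\cdot\1_{Q^\circ}$.
\end{definition}

In this subsection the superscripts $\pm$ are labels, $k$ is large, and constants do not depend on $k$, $Q$, $J$ or $f^\pm$. In particular, \eqref{reg} holds uniformly. By Theorem \ref{thm:uniq}, $X\ge0$. We have $\be X(t)=\int_0^tp_{t-s}*(f^+-f^-)(s)\,ds$. Hence $X=0$ up to time $t_0$, $\be X(t,x)\le Ce^{-cx^2}$, and
\begin{equation}\label{tail}
\int_{\R\setminus\hat I}\be X(t,x)\,dx\le Ce^{-c\kappa^2d^2/\tau}=O(d^\infty),\qquad t\le t_2,
\end{equation}
where $\hat I\subset I$ is the $\kappa d/2$-neighborhood of $I^\circ$. Set $D=\si_J(u^+)-\si_J(u^-)$.

\begin{lemma}\label{lem:mass}
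We have $\be\|D(t)\|_\cH^2\le C$ for $t\le T$, and $\be\|D(t)\1_{\R\setminus\hat I}\|_\cH^2=O(d^\infty)$ for $t\le t_2$. The mass $M(t)=\int_\R X(t,x)dx$ has the continuous version
\begin{equation}\label{mass}
M(t)=\int_0^t\!\!\int_\R(f^+-f^-)\,dy\,ds+\int_0^t\!\!\int_\R D\,dW .
\end{equation}
In particular, on $[t_1,T]$ it is a nonnegative martingale of mean at most $2\mu$.
\end{lemma}

\begin{proof}
Since $|D|\le C(1\wedge X^{\bg})$, we have $D^2\le CX$. Also $\be|\nabla_hD|^2\le C|h|^{2H\bg}$. Fix $\alpha\in(\nu,H\bg)$. A geometric mean of the two bounds gives $\be|\nabla_hD(t,x)|^2\le C|h|^{2\alpha}e^{-cx^2}$ for $|h|\le1$. This proves the first claim. Thus $\|D\|_2$ and $\cn_2D$ have Gaussian decay, and Proposition \ref{prop:point} gives $\|\Phi[D](t,x)\|_2\le Ce^{-|x|/2}$. So the stochastic Fubini theorem applies and yields \eqref{mass}.

Let $t\le t_2$. The quantity $\be\|\nabla_h(D\1_{\R\setminus\hat I})\|^2_{L^2}$ is $O(d^\infty)$ for all $h$, by \eqref{tail}. For $|h|\le1$ it is also at most $C|h|^{2\alpha}+C|h|$. Inserting the smaller bound in \eqref{Hnorm} proves the second claim.
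\end{proof}

Let $R=d^{-2\delta}\mu$ and $\ct_K=\inf\{t\ge t_1:M(t)\ge KR\}$. The next lemma makes the heuristic behind \eqref{theta} precise. It rests on the familiar local approximation of a solution by the solution of the additive equation; see \cite{QTWX} for rough noise and smooth coefficients.

\begin{lemma}\label{lem:local}
There are constants $K>1$ and $c>0$ with the following property. Let $1\le j\le J$, $\ep=b^{-j}$ and $\ell=\ep^{1/H}$. For $s\in[t_1+\ell^2,t_2]$, $x\in\R$ and $h\in[\ell,2\ell]$,
\[
\be\big[|\nabla_hD(s,x)|^2;\,\ct_K>s\big]\ge c\,\ep^{2\ga}\,\bp\big(\ep/b<X(s,x)\le\ep,\ \ct_1>s\big)-O(\ep^\infty).
\]
\end{lemma}

\begin{proof}
We may assume that $\ep$ is small. Put $s_0=s-\ell^2$, $\varsigma=\si_J(u^-(s_0,x))$ and $Z(y)=\Phi_{s_0}[1](s,y)$. Let $A_0=\{X(s_0,x)\le\ep^{7/8}\}$.

\emph{Step 1: Gaussian approximation.} Restarting \eqref{mild} at $s_0$, we have for $y\in\{x,x+h\}$
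\[
u^\pm(s,y)=\bar u^\pm(y)+\varsigma Z(y)+\ce^\pm(y),\qquad\ce^\pm(y)=\Phi_{s_0}[\si_J(u^\pm)-\varsigma](s,y),
\]
where $\bar u^\pm(y)$ is $\cf_{s_0}$-measurable. By \eqref{reg}, the field $\1_{A_0}(\si_J(u^\pm)-\varsigma)$ satisfies the hypotheses of Proposition \ref{prop:point} at scale $\ell$, with $G_0=C\ep^{7\bg/8}$ and $G_1=C\ep^{\bg}\ell^{H-1/2}$. Hence $\|\1_{A_0}\ce^\pm(y)\|_p\le C_p\ep^{1+7\bg/8}$. Also $\|X(s,x)-X(s_0,x)\|_p\le C_p\ep$. By Markov's inequality, there is an event $B$ of probability $O(\ep^\infty)$ outside of which
\[
|X(s,x)-X(s_0,x)|\le\tfrac12\ep^{7/8},\qquad\1_{A_0}|\ce^\pm(y)|\le\ep^{1+3\bg/4}.
\]
Let $z=\bar u^+(x)-\bar u^-(x)$ and
\[
A=A_0\cap\{\ep/2b\le z\le2\ep\}\cap\{\ct_1>s_0\}\in\cf_{s_0}.
\]
The event on the right-hand side of the lemma is contained in $A\cup B$. On $A\setminus B$, the variable $D(s,y)$ differs from
\[
\tilde D(y)=\si_J\big(\bar u^+(y)+\varsigma Z(y)\big)-\si_J\big(\bar u^-(y)+\varsigma Z(y)\big)
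\]
by at most $C\ep^{\bg(1+3\bg/4)}$. This is $o(\ep^\ga)$, since $\ga<\frac74$.

\emph{Step 2: Oscillation.} The Gaussian vector $(Z(x),Z(x+h))$ is independent of $\cf_{s_0}$. By \eqref{Hnorm}, its variances are $\ep^2\Gamma(0)$ and its covariance is $\ep^2\Gamma(h/\ell)$, where
\[
\Gamma(y)=c_{1,H}\int_0^1\!\!\int_\R e^{-t\xi^2}\cos(y\xi)|\xi|^{1-2H}d\xi\,dt .
\]
We have $\max_{[1,2]}|\Gamma|<\Gamma(0)$. So, given $\cf_{s_0}$ and $Z(x+h)$, the variable $Y=\bar u^-(x)+\varsigma Z(x)$ is Gaussian with variance between $c\ep^2$ and $C\ep^2$. Its density is at least $c/\ep$ on an interval of length $2\pi\ep$. Under this conditioning $\tilde D(x+h)$ is constant, while $\tilde D(x)=\si_J(Y+z)-\si_J(Y)$. Lemma \ref{lem:osc} therefore gives a constant $c_0\in(0,1)$ such that
\[
\bp\big(|\tilde D(x+h)-\tilde D(x)|\ge\ep^\ga/8b\;\big|\;\cf_{s_0}\big)\ge c_0\quad\text{on }A .
\]
On $A$ we have $M(s_0)\le R$, so $\bp(\ct_K\le s\,|\,\cf_{s_0})\le1/K$ by Doob's inequality. With $K=2/c_0$ we get
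\[
\bp\big(|\nabla_hD(s,x)|\ge\ep^\ga/16b,\ \ct_K>s\big)\ge\tfrac12c_0\bp(A)-\bp(B),
\]
which proves the lemma.
\end{proof}

We deduce that by time $t_2$ nearly all the expected mass of a cluster is carried by a rare event. This is the step that needs $\theta<\frac34$.

\begin{proposition}\label{prop:one}
We have $\be[M(t_2)\wedge d^{-\delta}\mu]\le Cd^\delta\mu$.
\end{proposition}

\begin{proof}
On $\{M(t_1)<KR\}$ the martingale stopped at $\ct_K$ is bounded by $KR$, and otherwise $\ct_K=t_1$. Hence
\[
\be\int_{t_1}^{t_2\wedge\ct_K}\|D(s)\|_\cH^2\,ds\le2KR\mu .
\]
Let $\ep_0=d^{2+2\delta}$ and $t_*=t_1+\kappa\tau/2$. Consider $\ep=b^{-j}\in[\ep_0,bd^{1/2}]$. Then $j\le J$, and $\ell^2=\ep^{2/H}\le\kappa\tau/2$ by \eqref{delta2}. In \eqref{Hnorm}, keep only $x\in I$ and $h\in[\ell,2\ell]$. Since $\ep^{2\ga}\ell^{2H-1}=\ep^{2\theta}$, Lemma \ref{lem:local} gives
\[
\int_{t_*}^{t_2}\!\!\int_I\be\big[X(s,x);\ \ep/b<X(s,x)\le\ep,\ \ct_1>s\big]dx\,ds\le C\ep^{1-2\theta}R\mu+O(\ep^\infty).
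\]
As $\theta>\frac12$, the sum over these $\ep$ is at most $C\ep_0^{1-2\theta}R\mu+O(d^\infty)$. This covers the values $\ep_0<X\le d^{1/2}$.

Larger values are negligible. Indeed, on $\{\ct_1>s\}$,
\[
X(s,x)\le d^{-2}R+d^{-2}\int_0^{d^2}|\nabla_hX(s,x)|\,dh .
\]
The first term equals $d^{1-\delta}$. The second is at most $C_pd^{2H}$ in $L^p(\Omega)$, and $2H>\frac12$. Thus $\be[X(s,x);X(s,x)>d^{1/2},\ct_1>s]=O(d^\infty)$. The mass outside $I$ is negligible by \eqref{tail}.

By optional stopping, $s\mapsto\be[M(s);\ct_1>s]$ is nonincreasing. Averaging over $[t_*,t_2]$, we obtain
\begin{align*}
\be[M(t_2);\ct_1>t_2]&\le\ep_0d+\frac{C\ep_0^{1-2\theta}R\mu}{\kappa\tau}+O(d^\infty)\\
&=\big(d^\delta+C\kappa^{-1}d^{\,3-4\theta-4\theta\delta}\big)\mu+O(d^\infty).
\end{align*}
By \eqref{delta2}, $3-4\theta-4\theta\delta\ge2\delta$. Since $\kappa^{-1}d^\delta=k^22^{-k}$, the right-hand side is at most $Cd^\delta\mu$. Finally $\bp(\ct_1\le t_2)\le2\mu/R=2d^{2\delta}$, so the event $\{\ct_1\le t_2\}$ contributes at most $2d^\delta\mu$.
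\end{proof}

The next estimate says that two clusters rarely survive together.

\begin{proposition}\label{prop:two}
Let $X,X'$ be clusters driven by the same noise and attached to distinct rectangles of generation $k$. Their masses satisfy
\[
\be[M(T)\wedge M'(T)]\le C2^{-k}\mu .
\]
\end{proposition}

\begin{proof}
Recall that $d^\delta=2^{-k}$. Suppose first that the rectangles have different time intervals, say that $Q'$ starts no earlier than $t_2$. By \eqref{mass}, $\be[M(T)|\cf_{t_2}]=M(t_2)$ and $\be[M'(T)|\cf_{t_2}]\le2\mu$. So the expectation is at most $\be[M(t_2)\wedge2\mu]$, and Proposition \ref{prop:one} applies.

Suppose now that the time intervals agree. Then $\hat I$ and $\hat I'$ are at distance at least $\kappa d$. By Jensen's inequality, $\|D\1_{\hat I}\|_{L^1}\le Cd^{1-\bg}M^{\bg}$. Lemma \ref{lem:mass} and \eqref{far} give, for $t\le t_2$,
\[
\be\langle D(t),D'(t)\rangle_\cH\le C(\kappa d)^{2H-2}d^{2-2\bg}\big(\be[M(t)M'(t)]\big)^{\bg}+O(d^\infty).
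\]
By \eqref{mass}, the finite number $Y=\mu^{-2}\sup_{t\le t_2}\be[M(t)M'(t)]$ therefore satisfies
\[
Y\le5+C\kappa^{-2}d^{2H-2\bg}\tau\mu^{2\bg-2}\,Y^{\bg}=5+Ck^4d^{\,2H-4(1-\bg)+\delta(2\bg-1)}\,Y^{\bg}.
\]
The power of $d$ is positive by \eqref{range}, so $Y\le C$. After $t_2$ the process $M\wedge M'$ is a supermartingale. Moreover,
\[
M\wedge M'\le M\wedge d^{-\delta}\mu+\frac{MM'}{d^{-\delta}\mu}.
\]
Take expectations at time $t_2$ and use Proposition \ref{prop:one}.
\end{proof}

\subsection{Failure of pathwise uniqueness}

\begin{theorem}\label{thm:nonuniq}
Let $\si=\si_\infty$ be given by \eqref{weier}. For every bounded measurable $u_0$ there are two solutions $u,v$ of \eqref{spde} on one filtered space, with initial condition $u_0$ and the same noise, such that $\bp(u(T)\ne v(T))>0$.
\end{theorem}

\begin{proof}
\emph{Step 1: A forcing that vanishes in the limit.} Fix a large $k_0$ and a rectangle $Q_0$ of generation $k_0$. Let $S$ be the set of points of $Q_0$ which lie in a core of generation $k$ for every $k>k_0$. Then
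\[
|S|\ge\Big(1-4\sum_{k>k_0}k^{-2}\Big)|Q_0|\ge(1-4/k_0)|Q_0| .
\]
For $n>k_0$ let $d_n=2^{-n/\delta}$ and
\[
f_n(t,x)=(-1)^{\lfloor x/d_n\rfloor}\1_S(t,x).
\]
This function has constant sign on each rectangle of generation $n$, and $f_n\to0$ weakly in $L^2$. Hence $\int_0^tp_{t-s}*f_n(s)(x)\,ds\to0$ for all $(t,x)$. Choose $J=J_n$ with $b^{-J}\le d_n^{2+2\delta}$, and denote by $u[f]$ the strong solution with data $(\si_J,u_0,f)$.

\emph{Step 2: Decomposition along the tree.} Order the rectangles of generation $n$ in $Q_0$ so that the descendants of each rectangle are consecutive. For $Q\subset Q_0$ of generation $k\in[k_0,n]$, let $f_Q$ be the restriction of $f_n$ to the rectangles that precede those contained in $Q$. Put
\[
w_Q=u[f_Q+f_n\1_Q](T)-u[f_Q](T).
\]
For $k<n$, telescoping shows that $w_Q$ is the sum of the $w_{Q'}$ over the children $Q'$ of $Q$. For $k=n$, Theorem \ref{thm:uniq} shows that $w_Q$ has a deterministic sign, so that $\be\|w_Q\|_{L^1}=|S\cap Q|$. For $k>k_0$,
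\[
X_Q=u[f_Q+\1_{S\cap Q}]-u[f_Q-\1_{S\cap Q}]
\]
is a cluster attached to $Q$. By comparison $|w_Q|\le X_Q(T)$, and so $\|w_Q\|_{L^1}\le M_Q(T)$.

\emph{Step 3: The cancellations are summable.} In any normed space,
\[
\Big\|\sum_iy_i\Big\|\ge2\max_i\|y_i\|-\sum_i\|y_i\|\ge\sum_i\|y_i\|-2\sum_{i<j}\|y_i\|\wedge\|y_j\| .
\]
Apply this in $L^1(\R)$ to the children of every rectangle. Generation $k$ contains at most $C|Q_0|/\mu$ pairs with a common parent. By Proposition \ref{prop:two},
\[
\be\|w_{Q_0}\|_{L^1}\ge|S|-C|Q_0|\sum_{k>k_0}2^{-k}\ge\tfrac12|Q_0|
\]
if $k_0$ is large enough, uniformly in $n$.

\emph{Step 4: Passage to the limit.} We have $w_{Q_0}=u[f_n](T)-u[0](T)$. By Lemma \ref{lem:comp} and Step 1, a subsequence of $(u[f_n],u[0],W)$ converges in law to $(u,v,W)$, where $u$ and $v$ both solve \eqref{spde} with coefficient $\si_\infty$. By \eqref{reg}, $\be|w_{Q_0}(x)|\to\be|u(T,x)-v(T,x)|$ along this subsequence. By \eqref{contr}, $\be|w_{Q_0}(x)|\le Ce^{-cx^2}$. Dominated convergence gives $\be\|u(T)-v(T)\|_{L^1}\ge\frac12|Q_0|$.
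\end{proof}

\subsection{Uniqueness in law and absence of strong solutions}

\begin{theorem}\label{thm:law}
Let $\si\in\cc^\ga$ with $\ga>\ga_*$, and assume that $0<\inf\si\le\sup\si<\infty$. Let $u_0$ be bounded and $H$-H\"older. Then the law of $(u,W)$ is the same for all solutions of \eqref{spde} with initial condition $u_0$.
\end{theorem}

\begin{proof}
We may assume \eqref{range}. Since $\theta>\ga-1$, we can choose $\vartheta<\theta$ with $\vartheta>\max(\ga-1,\frac{5+2H}{7+2H})$. Then
\begin{equation}\label{q}
H(\ga-\vartheta)>\nu,\qquad q:=\frac1{4(1-\vartheta)}\in\Big(1-\frac\nu4,\,1\Big).
\end{equation}
In this proof $\si_n=p_{1/n}*\si\in\cc^{\ga_c}$, and $U_n(W)$ is the strong solution with data $(\si_n,u_0,0)$. Let $u$ be any solution. We show that its finite-dimensional distributions, jointly with $W$, are the limits of those of $U_n(W)$. Fix a large $p$, and let $\la$ be a large parameter. Constants do not depend on $\la$ or $n$.

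\emph{Step 1: The coupling.} For $\eta>0$, Picard iteration gives a solution $v$ with data $(\si_n,u_0,\la(u-v))$, driven by $W^\eta$. By variation of constants,
\begin{align*}
v(t,x)={}&e^{-\la t}p_t*u_0(x)+\la\int_0^te^{-\la(t-s)}p_{t-s}*u(s)(x)\,ds\\
&+\int_0^t\!\!\int_\R e^{-\la(t-s)}p_{t-s}(x-y)\si_n(v(s,y))\,W^\eta(ds,dy).
\end{align*}
The first line is bounded and $H$-H\"older in $x$ in every $L^p(\Omega)$, uniformly in $\la$. Since $e^{-\la(t-s)}\le1$, the proof of Proposition \ref{prop:reg} gives $\|v\|_p\le C$ and $\|\nabla_hv\|_p\le C|h|^H$, uniformly in $\la,n,\eta$. By Lemma \ref{lem:comp} we may let $\eta\to0$. This changes the probability space but not the law of $(u,W)$. So from now on $\eta=0$, and $w=u-v$ satisfies
\begin{equation}\label{damped}
w(t,x)=\int_0^t\!\!\int_\R e^{-\la(t-s)}p_{t-s}(x-y)G(s,y)\,W(ds,dy),\qquad G=\si(u)-\si_n(v).
\end{equation}

\emph{Step 2: The size of $w$.} Let $E_0,E_1,G_0,G_1$ be the suprema over $(t,x)$ of $\|w\|_p$, $\cn_pw$, $\|G\|_p$ and $\cn_pG$. They are bounded. Proposition \ref{prop:point} and \eqref{hint} give
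\begin{equation}\label{EG}
E_0\le C(\la^{-H/2}G_0+\la^{-1/4}G_1),\qquad E_1\le C(\la^{1/4-H}G_0+\la^{-H/2}G_1).
\end{equation}
Write $G=(\si-\si_n)(u)+D$ with $D=\si_n(u)-\si_n(v)$. The first term tends to $0$ uniformly, and its increments are at most $C|h|^{H\bg}$ in $L^p(\Omega)$. So it contributes at most $\la^{-1}$ to $G_0$ and $G_1$ once $n\ge n(\la)$, which we assume.

If $\ga<1$, then $\|\nabla_hD\|_p\le C(E_0\wedge|h|^H)^\ga$. If $\ga>1$, then
\[
|\nabla_hD|\le C|\nabla_hw|+C\min\big(|w||\nabla_hu|^{\ga-1},|w|^{\ga-1}|\nabla_hu|\big)\le C|\nabla_hw|+C|w|^\vartheta|\nabla_hu|^{\ga-\vartheta}.
\]
In both cases $\|\nabla_hD\|_p\le C\|\nabla_hw\|_p+CE_0^\vartheta|h|^{H(\ga-\vartheta)}$; in the second we use H\"older's inequality and $\vartheta<1$. Put $E=E_0+\la^{-q}$. By \eqref{q},
\[
G_0\le CE^{\bg}\le CE^\vartheta,\qquad G_1\le C(E^\vartheta+E_1).
\]
For large $\la$, the second inequality in \eqref{EG} then yields $G_1\le CE^\vartheta$. The first shows that $Y=\la^qE$ satisfies
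\[
Y\le1+C\la^{q(1-\bg)-H/2}Y^{\bg}+CY^\vartheta .
\]
The power of $\la$ is negative by \eqref{range}, so $Y\le C$. We have proved that
\begin{equation}\label{sizes}
E_0\le C\la^{-q},\qquad G_0\le C\la^{H/2-q},\qquad G_1\le C\la^{1/4-q}.
\end{equation}

\emph{Step 3: The cost of the control.} These bounds do not make $\la w$ small, but they do so in the dual norm of $\cH$. Let $L=\log\la$, $I=[-L-1,L+1]$ and $r=\la^{-1/2}$. By \eqref{damped}, \eqref{bdg}, \eqref{kernel} and \eqref{sizes},
\[
\|p_r*w(t)(x)\|_p^2\le C\la^{-1}\big(r^{H-1}G_0^2+r^{-1/2}G_1^2\big)\le C\la^{-2q-1/4}.
\]
For $\varphi\in\cH$ supported in $I$, write
\[
\int_\R w\varphi\,dx=\int_\R(p_r*w)\varphi\,dx-\int_\R p_r(h)\int_\R w\,\nabla_h\varphi\,dx\,dh .
\]
By \eqref{sob}, this is at most $\Xi(t)(\|\varphi\|_{L^2}+\|\varphi\|_\cH)$ in absolute value, where
\[
\Xi(t)=\|p_r*w(t)\|_{L^2(I)}+C\int_\R p_r(h)|h|^\nu\|w(t)\|_{L^2(I\cup(I-h))}dh .
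\]
The preceding bounds give $\|\Xi(t)\|_p\le CL\la^{-q-\nu/4}$.

Let $\chi(x)=1\wedge(L+1-|x|)^+$ and $g=\chi/\si_n(v(t))$. Fix $\alpha\in(\nu,H\bg)$. By Kolmogorov's criterion, the norm $\|g\|_{C^\alpha(\R)}$ is at most $CL$ in $L^p(\Omega)$. By \eqref{prod} and \eqref{sob}, for $\phi\in\cH$,
\[
\|g\phi\|_{L^2}+\|g\phi\|_\cH\le C\|g\|_{C^\alpha}\big(\|\phi\|_\cH+\|\phi\|_{L^2(-L-2,L+2)}\big)\le CL\|g\|_{C^\alpha}\|\phi\|_\cH .
\]
Hence there is a predictable $\cH$-valued process $\Psi$ such that
\[
\langle\Psi(t),\phi\rangle_\cH=\la\int_\R\frac{\chi\,w(t)}{\si_n(v(t))}\,\phi\,dx,\qquad
\big\|\,\|\Psi(t)\|_\cH\big\|_{p/2}\le CL^3\la^{1-q-\nu/4}.
\]
By \eqref{q} the last bound is $O(\la^{-c})$, with $c>0$ independent of $p$. Let $\ct$ be the first time at which $\int_0^t\|\Psi\|^2_\cH ds$ reaches $1$. If $p$ was chosen large enough, then $\bp(\ct\le T)\le C\la^{-4}$.

\emph{Step 4: Change of measure.} Put $\tilde\Psi=\Psi\1_{[0,\ct]}$, and define
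\[
\frac{d\bq}{d\bp}=\exp\Big(-\int_0^T\!\!\int_\R\tilde\Psi\,dW-\frac12\int_0^T\|\tilde\Psi\|_\cH^2\,dt\Big),\qquad
\tilde W^j_t=W^j_t+\int_0^t\langle\tilde\Psi,e_j\rangle_\cH\,ds .
\]
The density is bounded in every $L^p(\Omega)$ and tends to $1$ in probability as $\la\to\infty$. By Girsanov's theorem, $\tilde W$ is a noise under $\bq$. Under $\bq$, the field $v$ is a solution driven by $\tilde W$ with data $(\si_n,u_0,f)$, where $f=\la w(1-\chi\1_{[0,\ct]})$. By H\"older's inequality, $f$ is a forcing under $\bq$, and
\[
\be_\bq|f(t,x)|\le C\la\1_{\{|x|>L\}}+C\la\,\bp(\ct\le T)^{1/2}.
\]
Theorem \ref{thm:uniq}, whose conclusion does not depend on the coefficient, gives for $|x|\le L$
\[
\be_\bq\big|v(t,x)-U_n(\tilde W)(t,x)\big|\le C\la\,e^{-(L-|x|)^2/2T}+C\la^{-1}.
\]
For fixed $x$ this tends to $0$ as $\la\to\infty$. So do $u-v$ and $\tilde W^j-W^j$, in probability, and $\bp-\bq$, in total variation. All these limits are uniform in $n\ge n(\la)$.

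Let $F$ be a bounded Lipschitz function of finitely many values of the solution and of the $W^j$. We have $\be_\bq F(U_n(\tilde W),\tilde W)=\be F(U_n(W),W)$. Letting $n\to\infty$ and then $\la\to\infty$, we conclude that $\be F(u,W)=\lim_n\be F(U_n(W),W)$. The limit does not depend on $u$.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $\frac14<H<\frac12$ and $0<\ga<2$.

\emph{(i)} If $\ga\ge\ga_c$, then \eqref{spde} has a pathwise unique strong solution for every $\si\in\cc^\ga$ and every bounded measurable $u_0$.

\emph{(ii)} If $\ga<\ga_c$, there is $\si\in\cc^\ga$ with $1\le\si\le3$ for which pathwise uniqueness fails for every bounded measurable $u_0$. If $u_0$ is moreover $H$-H\"older, then solutions exist and are unique in law, but none of them is strong.

In particular, \eqref{spde} is strongly well posed for all Lipschitz coefficients if and only if $H\ge\frac25$.
\end{corollary}

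\begin{proof}
Part (i) is Theorem \ref{thm:exist}. For (ii), take the function $\si_\infty$ of \eqref{weier} with an exponent in $(\ga\vee\ga_*,\ga_c)\setminus\{1\}$, and apply Theorems \ref{thm:nonuniq} and \ref{thm:law}. Suppose that some solution were of the form $U(W)$ with $U$ measurable. Every solution $(u',W')$ would have the law of $(U(W),W)$, and so $u'=U(W')$ a.s. This contradicts Theorem \ref{thm:nonuniq}. Finally, $\ga_c\le1$ exactly when $H\ge\frac25$.
\end{proof}

\end{document}
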